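\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\mo}{mod}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
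\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{The classification of commutants of fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the commutant categories of unitary fusion categories represented on hyperfinite factors not of type I. The complete invariant is the Drinfeld center, together with a flow of weights internal to it. For a fully faithful representation, this flow amounts to a Tannakian subcategory $\Rep(G)$ of the center and an ergodic flow with a faithful action of $G$, and all such data occur. This extends a theorem of Henriques and Penneys from types II and $\rm III_1$ to all types, and supplies its converse. The same invariant classifies the representations themselves, and the finite depth subfactors of hyperfinite type III factors, including type $\rm III_0$.

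We also show that, for arbitrary unitary tensor categories and arbitrary factors, two representations have equivalent commutants if and only if they are Morita equivalent.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Bim(R)$ be the tensor category of separable bimodules over a von Neumann algebra $R$. A \emph{representation} of a unitary fusion category $\cC$ on $R$ is a dagger tensor functor $\alpha:\cC\to\Bim(R)$. Its \emph{commutant} $\cC'$ consists of the bimodules equipped with a unitary half-braiding with $\cC$. Such commutants are basic examples of the bicommutant categories of Henriques \cite{Hen17,HP17}, which play the role of von Neumann algebras one categorical level up.

Henriques and Penneys \cite[Thm.~B]{HP23} proved that fully faithful representations of Morita equivalent unitary fusion categories have equivalent commutants, provided that the two factors are hyperfinite and are both of type II or both of type $\rm III_1$. With Tener, they computed the Drinfeld center of $\cC'$ \cite[\S2.2]{HPT23}, from which the Morita class of $\cC$ can be recovered. These results do not treat the types $\rm III_\lambda$ and $\rm III_0$, or representations which are not fully faithful. Nor do they say how much $\cC'$ remembers about $R$. We address all three points.

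To a representation $\alpha$ on a factor we attach its \emph{flow of weights} $\cF_\alpha$ (Def.~\ref{def:flow}). This is an algebra-like object over the Drinfeld center $\cZ(\cC)$, equipped with an action of $\bbR$. For the trivial category, it is the Connes--Takesaki flow of weights of $R$. Our main theorem says that it is the only invariant of $\cC'$ besides the center.

\begin{thmalpha}[Thm.~\ref{thm:main}]\label{A}
Let $\alpha_i:\cC_i\to\Bim(R_i)$, $i=0,1$, be representations of unitary fusion categories on hyperfinite factors not of type {\rm I}. Then
\[
\Big(\,\cC_0'\simeq\cC_1'\,\Big)\qquad\Longleftrightarrow\qquad
\Big(\,\big(\cZ(\cC_0),\cF_{\alpha_0}\big)\simeq\big(\cZ(\cC_1),\cF_{\alpha_1}\big)\,\Big).
\]
On the left is an equivalence of dagger tensor categories. On the right is a unitary braided equivalence which carries one flow to the other. If the $\alpha_i$ are fully faithful, these conditions hold if and only if $\cC_0'$ and $\cC_1'$ are equivalent as bicommutant categories.
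\end{thmalpha}

For fully faithful representations, the invariant is very concrete. A \emph{Tannakian flow} in $\cZ(\cC)$ is a triple $(G,j,X)$, where $G$ is a finite group, $j:\Rep(G)\to\cZ(\cC)$ is a fully faithful braided functor, and $X$ is an ergodic flow with a faithful action of $G$ commuting with the flow.

\begin{thmalpha}[Thms.~\ref{thm:unique} and \ref{thm:range}]\label{B}
Two representations of a unitary fusion category $\cC$ on hyperfinite factors not of type {\rm I} are isomorphic if and only if their flows of weights are. The isomorphism classes of fully faithful ones correspond bijectively to the isomorphism classes of Tannakian flows in $\cZ(\cC)$.
\end{thmalpha}

In type II, the flow $X$ is a line, and in type $\rm III_1$ it is a point. In both cases $G$ must be trivial, and we recover the theorem of Henriques and Penneys. In the other types, its conclusion fails. For instance, $\bbZ/2$ has three fully faithful representations on the hyperfinite $\rm III_\lambda$ factor, $0<\lambda<1$, and their commutants are pairwise inequivalent (Ex.~\ref{ex:Z2}). The restriction on the type can be dropped for $\cC$ exactly when $\cZ(\cC)$ has no non-trivial Tannakian subcategory (Cor.~\ref{cor:when}).

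The passage from representations to commutants needs neither finiteness nor hyperfiniteness. Call two representations \emph{Morita equivalent} if they are the corners of a representation of a $2\times2$ rigid $\rm C^*$-tensor category.

\begin{thmalpha}[Thm.~\ref{thm:rigid}]\label{C}
Two representations of unitary tensor categories on factors have equivalent commutants if and only if they are Morita equivalent. In particular, for factors $R$ and $S$, we have $\Bim(R)\simeq\Bim(S)$ if and only if $R$ and $S$ are Morita equivalent.
\end{thmalpha}

The proofs are organized as follows. Theorem~\ref{C} comes from a Yoneda lemma, modeled on Morita's double centralizer theorem for generators. That lemma also extends the bicommutant theorem of \cite{HP17} to all representations of all unitary tensor categories (Thm.~\ref{thm:bicomm}). For Theorem~\ref{B}, the analytic input is Tomatsu's uniqueness theorem for centrally free actions \cite{Tom18}, together with the Masuda--Tomatsu description of approximately inner and centrally trivial endomorphisms \cite{MT09}. A general representation is not centrally free, and its objects need not have Connes--Takesaki modules. The key step is to show that a single Morita equivalence removes both obstacles (Prop.~\ref{prop:normal}). It is built from Izumi's modular endomorphisms \cite{Izu03}.

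Several cases of the uniqueness statement in Theorem~\ref{B} were known. For types II and $\rm III_1$, see \cite{Pop95,Izu17,Tom18,HP23}, and see \cite{BCEGP} for multifusion categories on $\rm II_1$ multifactors. Actions of discrete amenable groups are classified in all types \cite{KST98}. Masuda \cite{Mas16} treats tensor categories with trivial modular part and trivial modules, and Masuda and Tomatsu \cite{MT13} treat discrete Kac algebras under assumptions on these two invariants. For subfactors of type $\rm III_\lambda$ with a common discrete decomposition, see \cite{Loi92,Pop95}. Our invariant is a Morita invariant relative of Winsl\o w's flow of weights of a subfactor \cite{Win95}. We know of no earlier classification covering all finite depth subfactors of hyperfinite $\rm III_0$ factors (Cor.~\ref{cor:subfactor}).

\section{Representations of unitary tensor categories}

\subsection{Representations and commutants}

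Von Neumann algebras are non-zero and have separable preduals, and modules are separable. A \emph{unitary tensor category} is a rigid $\rm C^*$-tensor category with simple unit, direct sums and subobjects, whose set $\Irr(\cC)$ of classes of simple objects is countable. It is \emph{fusion} if that set is finite. We write $\ev_c:\bar c\otimes c\to1$ and $\coev_c:1\to c\otimes\bar c$ for standard solutions of the conjugate equations, and $d_c$ for the dimension. We often omit the sign $\otimes$ between objects.

Functors between $\rm C^*$-categories are dagger functors, and all tensor structures, module structures and half-braidings are unitary. In particular, $\simeq$ always denotes a dagger equivalence. Half-braidings are written $e_{z,c}:zc\to cz$.

Let $\Mod(R)$ be the category of left $R$-modules. Connes fusion identifies $S$-$R$-bimodules with normal functors $\Mod(R)\to\Mod(S)$ \cite{Rie74,HNP24}. A representation of $\cC$ on $R$ is thus a $\cC$-module structure on $\cM=\Mod(R)$, and
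\[
\cC'=\End_\cC(\cM)
\]
is the category of normal module endofunctors. An \emph{isomorphism} of representations \cite[Def.~3.1]{HP23} is an equivalence of module categories. Isomorphic representations have equivalent commutants. They live on Morita equivalent algebras, so types $\rm II_1$ and $\rm II_\infty$ are not distinguished.

\subsection{Morita contexts}

\begin{defn}
A \emph{Morita context} between unitary tensor categories $\cC_0$ and $\cC_1$ is a rigid $\rm C^*$-tensor category $\cE$ with $1=1_0\oplus1_1$, such that the $\cE_{ij}:=1_i\otimes\cE\otimes1_j$ are non-zero, together with identifications $\cE_{ii}=\cC_i$. A representation of $\cE$ is a tensor functor $\gamma:\cE\to\Bim(R_0\oplus R_1)$ sending $1_i$ to $L^2R_i$. Its \emph{corners} are its restrictions $\cC_i\to\Bim(R_i)$. Two representations are \emph{Morita equivalent} if they are isomorphic to the corners of some such $\gamma$.
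\end{defn}

\begin{lem}\label{lem:extend}
Let $\cE$ be a Morita context, and $\alpha_0$ a representation of $\cC_0$ on a factor $R_0$. Then $\alpha_0$ is a corner of a representation $\gamma$ of $\cE$ on $R_0\oplus S$, for some finite index extension $S\supset R_0$. If $\alpha_0$ is fully faithful, then so is $\gamma$, and $S$ is a factor. If $S$ is a factor and $R_0$ is hyperfinite and not of type {\rm I}, then $S$ is hyperfinite and not of type {\rm I}.
\end{lem}

\begin{proof}
For a simple $x\in\cE_{10}$, the object $Q=\bar xx$ is a Q-system in $\cC_0$, and $\cE$ is the category of bimodules over $1\oplus Q$. The Q-system $\alpha_0(Q)$ is $L^2S$ for a finite index extension $S\supset R_0$, and its modules are the $S$-modules \cite{Lon94,CHJP22}. This defines $\gamma$. Morphisms between objects in its image are maps of $R_0$-bimodules which commute with the actions of $Q$. So $\gamma$ is fully faithful if $\alpha_0$ is, and then $Z(S)=\End(1_1)=\bbC$. The last assertion holds for every finite index inclusion of factors.
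\end{proof}

Suppose that the $\cC_i$ are fusion. The restriction functors $\cZ(\cE)\to\cZ(\cC_i)$ are braided equivalences, and so define a braided equivalence
\[
\Theta_\cE:\cZ(\cC_0)\to\cZ(\cC_1).
\]
Every braided equivalence is isomorphic to one of this form. This is \cite[Thm.~1.1]{ENO10}. It holds in the unitary setting because module categories over unitary fusion categories are unitarizable \cite{CGGH23}, as are tensor equivalences between unitary fusion categories and the isomorphisms between them \cite{Reu23}.

\section{Commutant categories}

\subsection{A Yoneda lemma}

Let $\cB$ be a $\rm C^*$-tensor category with a decomposition $1=1_0\oplus1_1$, and put $\cB_{ij}=1_i\otimes\cB\otimes1_j$. Assume that we are given
\begin{equation}\label{eq:gen}
x\in\cB_{01},\qquad y\in\cB_{10},\qquad\text{and an isometry }v:1_1\to yx.
\end{equation}
Module categories are assumed to have subobjects. For a left $\cB$-module category $\cN$, put $\cN_i=1_i\cN$.

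\begin{lem}\label{lem:yoneda}
The functor $Y:\cN_1\to\Fun_{\cB_{00}}(\cB_{01},\cN_0)$ given by $Y(n)(b)=bn$ is an equivalence.
\end{lem}

\begin{proof}
For a module transformation $\eta:Y(n)\to Y(n')$, put
\[
\xi=(v^*\otimes1_{n'})(1_y\otimes\eta_x)(v\otimes1_n):n\to n'.
\]
If $b\in\cB_{01}$, then $by\in\cB_{00}$, so $1_{by}\otimes\eta_x=\eta_{byx}$. Naturality of $\eta$ with respect to $1_b\otimes v$ now gives $1_b\otimes\xi=\eta_b$. If $\eta=Y(\xi_0)$, then $\xi=\xi_0$. Hence $Y$ is fully faithful.

For a module functor $F$, the maps
\[
F(b)\xrightarrow{F(1_b\otimes v)}F(byx)\cong byF(x)
\]
form an isometric module transformation $F\to Y(yF(x))$. Its range projection is $Y(p)$ for a projection $p$ on $yF(x)$. So $F$ is isomorphic to $Y$ of the range of $p$.
\end{proof}

\begin{cor}\label{cor:restrict}
For $\cB$-module categories $\cM$ and $\cN$, restriction
$\Fun_\cB(\cM,\cN)\to\Fun_{\cB_{00}}(\cM_0,\cN_0)$
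is an equivalence. In particular:
\begin{enumerate}
\item For any representation of a Morita context $\cE$, the restrictions $\cE'\to\cC_i'$ are tensor equivalences.
\item Two representations of $\cE$ whose $i$th corners are isomorphic are themselves isomorphic.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\cB$ act on $\hat\cN=\Fun_{\cB_{00}}(1_0\otimes\cB,\cN_0)$ by $(aF)(b)=F(ba)$. Then $n\mapsto(b\mapsto bn)$ is a $\cB$-module functor $\cN\to\hat\cN$. It is an equivalence on $\cN_1$ by the lemma, and on $\cN_0$ by evaluation at $1_0$. A $\cB_{00}$-module functor $F_0:\cM_0\to\cN_0$ defines the $\cB$-module functor
\[
F:\cM\to\hat\cN\simeq\cN,\qquad m\mapsto\big(b\mapsto F_0(bm)\big).
\]
This construction is inverse to restriction. For $m\in\cM_1$, the object $F(m)$ is naturally a summand of $yF_0(xm)$, so $F$ is normal when $F_0$ and the actions are.

In a Morita context, \eqref{eq:gen} holds with $y=\bar x$ for any simple $x$, and also with the indices exchanged. Both assertions follow, since restriction respects composition.
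\end{proof}

For fully faithful representations of multifusion categories, (1) is \cite[Thm.~C]{HP23}.

\subsection{The bicommutant}

Let $\cC$ be a unitary tensor category represented on a von Neumann algebra $R$, and put $\cM=\Mod(R)$. Let $\cH=\Hilb(\cC)$ be the category of sums $\bigoplus_{c\in\Irr(\cC)}H_c\otimes c$, where the $H_c$ are separable Hilbert spaces. The action of $\cC$ on $\cM$ extends to $\cH$, and normal $\cC$-module functors are automatically $\cH$-module functors.

For $a\in\cC$ and simple $b,c$, let $W(c,ab)$ be an orthonormal basis of isometries in $\cC(c,ab)$. For $w\in W(c,ab)$, let $\hat w:\bar ca\to\bar b$ be the mate of $w^*$. Taking traces gives $\hat w_1\hat w_2^*=\delta_{w_1,w_2}\,d_c/d_b$. The next lemma uses a variant of the regular half-braiding \cite{NY16,HP17}.

\begin{lem}\label{lem:Gamma}
There is a normal $\cC$-module functor $\Gamma:\cM\to\cH$ such that $\Gamma(K)$ contains $1$ for every $K\ne0$.
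\end{lem}

\begin{proof}
Write $|\cdot|$ for the underlying Hilbert space, and put $\Gamma(K)=\bigoplus_c|\bar cK|\otimes c$. Define $\Gamma(aK)\to a\Gamma(K)$ by
\[
\sum_{b,c}\ \sum_{w\in W(c,ab)}\sqrt{d_b/d_c}\;\,|\hat w\otimes1_K|\otimes w\ :\
\bigoplus_c|\bar caK|\otimes c\longrightarrow\bigoplus_b|\bar bK|\otimes ab.
\]
This map is independent of the bases, and natural in $a$ and $K$. It is unitary, because the isometries $w$ decompose $ab$ and the isometries $\sqrt{d_b/d_c}\,\hat w^*$ decompose $\bar ca$. It is multiplicative in $a$, because products of orthonormal bases are orthonormal bases, mates compose, and the scalars multiply. Finally, the multiplicity space of $1$ in $\Gamma(K)$ is $|K|$.
\end{proof}

\begin{thm}\label{thm:bicomm}
The canonical functor $\Hilb(\cC)\to\cC''$ is an equivalence.
\end{thm}

\begin{proof}
Let $\cB=\End_\cC(\cM\oplus\cH)$, with index $0$ for $\cM$ and $1$ for $\cH$. Then $\cB_{00}=\cC'$, and evaluation at $1\in\cH$ gives equivalences $\cB_{01}\simeq\cM$ and $\cB_{11}\simeq\cH$. Condition \eqref{eq:gen} holds with $x$ any non-zero object of $\cM$ and $y=\Gamma$. Apply Lemma~\ref{lem:yoneda} to $\cN=\cB\otimes1_1$. It says that $h\mapsto(K\mapsto hK)$ is an equivalence $\cH\to\End_{\cC'}(\cM)=\cC''$.
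\end{proof}

\subsection{Recovering a representation from its commutant}

\begin{thm}[Thm.~\ref{C}]\label{thm:rigid}
Let $\alpha_i:\cC_i\to\Bim(R_i)$ be representations of unitary tensor categories on factors. Then $\cC_0'\simeq\cC_1'$ if and only if $\alpha_0$ and $\alpha_1$ are Morita equivalent.
\end{thm}

\begin{proof}
One direction is Corollary~\ref{cor:restrict}. For the other, let $\Psi:\cC_0'\to\cC_1'$ be an equivalence. It is normal, since it induces $*$-isomorphisms of endomorphism algebras. The category $\cT=\cC_0'$ acts on $\cM_0=\Mod(R_0)$, and through $\Psi$ on $\cM_1=\Mod(R_1)$. Let
\[
\cG=\End_\cT(\cM_0\oplus\cM_1).
\]
By Theorem~\ref{thm:bicomm}, $\cG_{ii}\simeq\Hilb(\cC_i)$, and the forgetful functor $\cG\to\Bim(R_0\oplus R_1)$ restricts to $\alpha_i$ on $\cC_i$.

It suffices to find a non-zero dualizable object in $\cG_{10}$. Indeed, the dualizable objects of $\cG$ have finite dimensional endomorphism algebras \cite{LR97}, so those in $\cG_{ii}$ are exactly the objects of $\cC_i$. The dualizable objects then form the required Morita context.

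\emph{Step 1: $\cG_{10}\neq0$.} For $K\in\cM_0$, let $t_K\in\cT$ be the module functor $K_1\mapsto\Gamma(K_1)K$. It is non-zero if $K$ is. For $t\in\cT$, the module structure of $t$ gives coherent unitaries $t\circ t_K\cong t_{t(K)}$. Therefore
\[
X(K):=\Psi(t_K)(L^2R_1)
\]
defines a non-zero normal $\cT$-module functor $X:\cM_0\to\cM_1$.

\emph{Step 2: a partial duality.} By symmetry, there is a non-zero $Y\in\cG_{01}$. As $R_1$ is a factor, $YX\ne0$, so $YX$ contains a simple object $a\in\cC_0$. After replacing $Y$ by $\bar aY$, we have an isometry $r:1_0\to YX$.

Choose isometries $w_n:c_n\to XY$, with $c_n\in\cC_1$ and $\sum w_nw_n^*=1$. The morphisms
\[
h_n=(w_n^*\otimes1_X)(1_X\otimes r):X\to c_nX
\]
satisfy $\sum h_n^*h_n=1_X$. Fix $n$ with $h_n\ne0$, and drop it from the notation. Put $Y_1=Y\bar c$, and define
\begin{align*}
\epsilon&=\coev_c^*\,(w^*\otimes1_{\bar c}):XY_1\to1_1,\\
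\eta&=(1_{Y\bar c}\otimes h^*)(1_Y\otimes\ev_c^*\otimes1_X)\,r:1_0\to Y_1X.
\end{align*}
The interchange law and the conjugate equation for $c$ give
$(\epsilon\otimes1_X)(1_X\otimes\eta)=h^*h$.

\emph{Step 3: a dualizable summand.} Let $u:X_0\to X$ be an isometry onto a non-zero spectral subobject of $h^*h$ on which $k=u^*h^*hu$ is invertible. Then
\[
\epsilon_0=\epsilon\,(u\otimes1_{Y_1})\qquad\text{and}\qquad\eta_0=(1_{Y_1}\otimes k^{-1}u^*)\,\eta
\]
satisfy $(\epsilon_0\otimes1)(1\otimes\eta_0)=1_{X_0}$. It follows that $(1\otimes\epsilon_0)(\eta_0\otimes1)$ is an idempotent on $Y_1$, and that its image is a dual of $X_0$. In a $\rm C^*$-tensor category, a one-sided dual is two-sided.
\end{proof}

If both $\cC_i$ are trivial, every simple object of $\cE_{10}$ is invertible. This gives the statement about $\Bim(R)$ in Theorem~\ref{C}.

\section{The flow of weights of a representation}

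From now on, $\cC$ is a unitary fusion category.

\subsection{The canonical extension}

For a factor $R$, let $L$ be the countably infinite multiple of ${}_RL^2R$, and let $M=\End_R(L)$. This is an infinite factor Morita equivalent to $R^{\rm op}$, with the same flow of weights as $R$. A non-zero normal functor $\Mod(R)\to\Mod(R_1)$ sends $L$ to a module isomorphic to $L_1$, and so is given by a homomorphism $M\to M_1$. Under this dictionary, tensor product becomes composition, dualizable means finite index, and the morphism spaces are
\[
(\rho,\sigma)=\{T:T\rho(x)=\sigma(x)T\text{ for all }x\}.
\]
A representation of $\cC$ becomes a cocycle action $c\mapsto\alpha_c\in\End(M)$, and isomorphism becomes cocycle conjugacy. We use this language freely.

Let $\wt M=M\rtimes_{\sigma^\varphi}\bbR$ be the core of $M$. It is generated by $M$ and unitaries $\lambda_t^\varphi$, and is independent of the weight $\varphi$. The dual action $\theta$ has fixed points $M$, and $(Z(\wt M),\theta)$ is the flow of weights \cite{CT77}.

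Let $\rho:N\to M$ be a finite index homomorphism of infinite factors, with standard left inverse $\phi_\rho$, and put $\varphi_\rho=d_\rho\,\varphi\circ\phi_\rho$. Izumi's \emph{canonical extension} $\wt\rho:\wt N\to\wt M$ extends $\rho$ and sends $\lambda_t^\varphi$ to $\lambda_t^{\varphi_\rho}$. It satisfies
\begin{equation}\label{eq:canon}
\wt\rho\,\theta_s=\theta_s\wt\rho,\qquad\wt{\rho\sigma}=\wt\rho\,\wt\sigma,\qquad(\rho,\sigma)=(\wt\rho,\wt\sigma)^\theta.
\end{equation}
This is stated in \cite[Thm.~2.4, Prop.~2.5]{Izu03} for endomorphisms of type III factors, and it holds in general for the following reasons. The extension exists and commutes with $\theta$ because $\rho$ intertwines the modular groups of $\varphi$ and $\varphi_\rho$. It is multiplicative because minimal expectations compose. Lastly, for $T\in(\rho,\sigma)$ and a faithful state $\varphi$, the trace property of standard left inverses gives $\varphi_\rho(xT)=\varphi_\sigma(Tx)$. Hence $T\lambda_t^{\varphi_\rho}=\lambda_t^{\varphi_\sigma}T$.

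\subsection{The flow of weights}

Let $\cS$ be a linear tensor category with a tensor functor from $\cC$, which we suppress from the notation. For $z\in\cZ(\cC)$, put
\[
\cF_\cS(z)=\big\{s\in\cS(1,z):e_{z,c}(s\otimes1_c)=1_c\otimes s\text{ for all }c\in\cC\big\}.
\]
This is the space of morphisms $1\to z$ in the commutant of $\cC$ in $\cS$.

\begin{defn}\label{def:flow}
For a representation $\alpha$ on a factor, let $\cC^\alpha$ be the tensor category with the same objects as $\cC$, and with $\cC^\alpha(a,b)=(\wt\alpha_a,\wt\alpha_b)$. By \eqref{eq:canon}, it receives a tensor functor from $\cC$, and carries an action $\theta$ of $\bbR$ which fixes the image of $\cC$.

The \emph{flow of weights} of $\alpha$ is the functor $\cF_\alpha:=\cF_{\cC^\alpha}$ from $\cZ(\cC)$ to vector spaces, equipped with:
\begin{itemize}
\item the products $\otimes:\cF_\alpha(z)\times\cF_\alpha(z')\to\cF_\alpha(zz')$ and the unit $1\in\cF_\alpha(1)$;
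\item the antilinear maps $\cF_\alpha(z)\to\cF_\alpha(\bar z)$ given by $s^\sharp=(s^*\otimes1_{\bar z})\coev_z$;
\item the action $\theta$.
\end{itemize}
An isomorphism of flows is a natural isomorphism which preserves this structure.
\end{defn}

The next lemma is closely related to the factorization $\Bim(R)\simeq\cC'\boxtimes_{\cZ(\cC)}\cC$ of \cite{HPT23}.

\begin{lem}\label{lem:ladder}
For all $a,b\in\cC$, the following map is bijective:
\[
\bigoplus_{z\in\Irr\cZ(\cC)}\cF_\cS(z)\otimes\cC(za,b)\longrightarrow\cS(a,b),\qquad s\otimes h\mapsto h\circ(s\otimes1_a).
\]
\end{lem}

\begin{proof}
By Frobenius reciprocity, we may take $a=1$. Let $I(b)=\bigoplus_ccb\bar c\in\cZ(\cC)$. Its half-braiding with an object $a$ is $\sum\sqrt{d_{c'}/d_c}\;w\otimes1_b\otimes\hat w$, summed over $c$, $c'$ and $w\in W(c,ac')$. Let $\pi:I(b)\to b$ be the projection onto the summand $c=1$.

For $U$ in the commutant of $\cC$ in $\cS$, composition with $\pi$ is a bijection from the morphisms $f:U\to I(b)$ of that commutant onto $\cS(U,b)$. This is the usual induction adjunction, with inverse
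\[
s\mapsto\sum_c\sqrt{d_c}\,(1_c\otimes s\otimes1_{\bar c})(e_{U,c}\otimes1_{\bar c})(1_U\otimes\coev_c).
\]
(The formula commutes with the half-braidings because $\sum_{c,w}ww^*=1$. Conversely, the $c'=1$ component of the equation saying that $f$ commutes with them expresses $f$ in terms of $\pi f$.)

Taking $U=1$ gives $\cS(1,b)\cong\cF_\cS(I(b))$. By semisimplicity of $\cZ(\cC)$, the latter is $\bigoplus_z\cF_\cS(z)\otimes\Hom_{\cZ(\cC)}(z,I(b))$. The same adjunction for $\cS=\cC$ identifies $\Hom_{\cZ(\cC)}(z,I(b))$ with $\cC(z,b)$.
\end{proof}

\begin{cor}\label{cor:core}
We have $\cF_\alpha\cong\cF_\beta$ if and only if there is a $\theta$-equivariant isomorphism of dagger tensor categories $\cC^\alpha\to\cC^\beta$ which is the identity on objects and commutes with the functors from $\cC$.
\end{cor}

\begin{proof}
The flow $\cF_\alpha$ is defined in terms of $\cC^\alpha$. Conversely, write $[s,h]=h(s\otimes1)$ for $s\in\cF_\alpha(z)$ and $h\in\cC(za,b)$. These span the morphisms of $\cC^\alpha$, with no relations other than naturality in $z$, and
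\begin{gather*}
[s',h']\circ[s,h]=[s'\otimes s,\,h'(1\otimes h)],\qquad
[s,h]^*=[s^\sharp,\,(\ev_z\otimes1)(1\otimes h^*)],\\
[s,h]\otimes1_c=[s,\,h\otimes1_c],\qquad
1_c\otimes[s,h]=[s,\,(1_c\otimes h)(e_{z,c}\otimes1)],\qquad
\theta_t[s,h]=[\theta_ts,h].
\end{gather*}
The right hand sides involve only $\cC$ and the structure of $\cF_\alpha$.
\end{proof}

\begin{prop}\label{prop:invariant}
If $\alpha_0$ and $\alpha_1$ are the corners of a representation $\gamma$ of a Morita context $\cE$ on two factors, then $\cF_{\alpha_1}\circ\Theta_\cE\cong\cF_{\alpha_0}$.
\end{prop}

\begin{proof}
By \eqref{eq:canon}, $\wt\gamma$ is an action of $\cE$ on the two cores. For $z=z_0\oplus z_1\in\cZ(\cE)$, let $\cF_\gamma(z)$ be the space of morphisms $1\to\wt\gamma(z)$ in the commutant of $\wt\gamma$. The restrictions $\cF_\gamma(z)\to\cF_{\alpha_i}(z_i)$ preserve products, units, $\sharp$ and $\theta$. They are bijective by Corollary~\ref{cor:restrict}, which does not require the algebras to be factors.
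\end{proof}

\subsection{Free representations}

\begin{defn}
A representation is \emph{free} if $(\id,\wt\alpha_c)=0$ for every simple $c\not\cong1$.
\end{defn}

\begin{lem}\label{lem:free}
Let $\alpha$ be free, and put $Z=Z(\wt M)$. Then $\alpha$ is fully faithful. For simple $c$, the endomorphism $\wt\alpha_c$ restricts to an automorphism $\mo(c)$ of $(Z,\theta)$. These automorphisms form a finite group $G$, and define a faithful grading $\cC=\bigoplus_{g\in G}\cC_g$.
\end{lem}

\begin{proof}
Freeness gives $(\id,\wt\alpha_c)=Z\otimes\cC(1,c)$ for all $c$. Frobenius reciprocity then gives $\cC^\alpha(a,b)=Z\otimes\cC(a,b)$. Taking fixed points shows that $\alpha$ is fully faithful.

For simple $c$, we get $\wt\alpha_c(Z)\subset(\wt\alpha_c,\wt\alpha_c)=Z$. If $w:c\to ab$ is an isometry, with $a,b,c$ simple, and $f\in Z$, then
\[
w\,\wt\alpha_c(f)=\wt\alpha_a\wt\alpha_b(f)\,w=w\,\wt\alpha_a\wt\alpha_b(f).
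\]
So $\mo(c)=\mo(a)\mo(b)$. In particular, $\mo(\bar c)$ is inverse to $\mo(c)$.
\end{proof}

The automorphism $\mo(c)$ is the \emph{Connes--Takesaki module} of $\alpha_c$, in the sense of \cite{Izu03}.

An endomorphism $\rho$ is \emph{modular} if $\wt\rho=\sum_{i=1}^nv_i(\cdot)v_i^*$ for isometries $v_i\in\wt M$ with $\sum v_iv_i^*=1$. Izumi proved that, in type III, the modular endomorphisms are closed under sums, products, conjugates and subobjects, and that an irreducible $\rho$ with $(\id,\wt\rho)\neq0$ is modular \cite[Thm.~3.3, Prop.~3.4]{Izu03}. Crossed products by modular endomorphisms are also studied in that paper. We need to know their effect on the rest of the category.

\begin{prop}\label{prop:normal}
Every fully faithful representation of $\cC$ on a factor $M$ is Morita equivalent to a free representation on a factor $P$. The flow of weights of $P$ is a finite extension of that of $M$.
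\end{prop}

\begin{proof}
If $M$ is semifinite, then $\wt M=M\otimes L^\infty(\bbR)$ and $(\id,\wt\rho)\subset(\id,\rho)\otimes L^\infty(\bbR)$. So the representation is already free. Assume that $M$ is of type III. Regard $\cC$ as a full subcategory of $\End(M)$, and let $\cC_m$ be the fusion subcategory of modular objects.

\emph{Step 1: $\cC_m$ is Tannakian.} For $\rho\in\cC_m$, the space $H_\rho=(\id,\wt\rho)$ is a free $Z(\wt M)$-module, with the $v_i$ as an orthonormal basis. Multiplication identifies $H_\rho\otimes_{Z(\wt M)}H_\sigma$ with $H_{\rho\sigma}$. So there is a unique unitary $\varepsilon_{\rho,\sigma}\in(\wt\rho\wt\sigma,\wt\sigma\wt\rho)$ with
\[
\varepsilon_{\rho,\sigma}\,vw=wv\qquad(v\in H_\rho,\ w\in H_\sigma).
\]
By uniqueness, it is fixed by $\theta$, and hence is a morphism of $\cC$. These unitaries form a symmetric braiding on $\cC_m$. Evaluating $H_\rho$ at a character of the $\rm C^*$-algebra $Z(\wt M)$ gives a symmetric fiber functor. By Tannaka duality, $\cC_m\simeq\Rep(K)$ for a finite group $K$.

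Let $Q\in\cC_m$ be the Q-system of functions on $K$. Let $\cE$ be the associated Morita context from $\cC$ to the category $\cD$ of $Q$-bimodules. Lemma~\ref{lem:extend} extends our representation to a fully faithful representation of $\cE$. This provides a factor $P$ and an inclusion $\iota:M\to P$ with $\bar\iota\iota=Q$. We regard $\wt M$ as a subalgebra of $\wt P$.

\emph{Step 2: $\wt M'\cap\wt P=Z(\wt P)$.} Frobenius reciprocity identifies $\wt M'\cap\wt P=(\wt\iota,\wt\iota)$ with $H_Q$. Up to order, the product corresponds to $(s,s')\mapsto m\,ss'$, where $m$ is the multiplication of $Q$. Since $m\,\varepsilon_{Q,Q}=m$, the algebra $\wt M'\cap\wt P$ is commutative.

Put $r=\coev_\iota\in(\id_P,\iota\bar\iota)$. Each $x\in\wt P$ equals $\ev_\iota\,\wt{\bar\iota}(x)\,r$, so $\wt P=\wt Mr$. Let $v_i$ be an orthonormal basis of $H_Q$. For $x\in\wt M$ we have $rx=\wt Q(x)r$, so the elements $v_i^*r$ commute with $\wt M$. Since $r=\sum v_i(v_i^*r)$, the algebra $\wt P$ is generated by $\wt M$ and $\wt M'\cap\wt P$. The latter commutes with both, and so is the center of $\wt P$. In particular, $Z(\wt P)\cong H_Q$ contains $Z(\wt M)$ and has finite rank over it.

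\emph{Step 3: the representation of $\cD$ is free.} Let $\sigma\in\cD$ be simple, and let $0\ne s\in(\id,\wt\sigma)$. Then $s\in(\wt\iota,\wt\sigma\wt\iota)$, so $(\id,\wt{\bar\iota\sigma\iota})\ne0$. Hence $\bar\iota\sigma\iota$ contains a simple $\rho\in\cC_m$, and $\sigma$ is contained in $\iota\rho\bar\iota$.

In $\Rep(K)$, the $Q$-module $Q\otimes\rho$ is a multiple of $Q$. So $\iota\rho$ is a multiple of $\iota$, and there is an isometry $w\in(\sigma,\iota\bar\iota)$. By Step~2 and Frobenius reciprocity, $(\id,\wt{\iota\bar\iota})=Z(\wt P)\,r$. Thus $ws=fr$ for some $f\in Z(\wt P)$, and $s=f\,w^*r$. It follows that $w^*r$ is a non-zero element of $(\id,\sigma)$, so $\sigma\cong\id$.
\end{proof}

\section{Representations on hyperfinite factors}

In this section, all factors are hyperfinite and not of type I.

\subsection{Uniqueness of representations}

We use the following known results. Approximate innerness, central triviality and approximate unitary equivalence are defined in \cite{MT09,Tom18}. They enter our argument only through these statements.

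\begin{thm}\label{thm:known}
Let $M$ be an infinite hyperfinite factor not of type {\rm I}, and let $\rho,\sigma$ be endomorphisms of finite index.
\begin{enumerate}
\item {\rm\cite{Con76,Kri76,Haa87,ST98}} Every ergodic flow is the flow of weights of such a factor. Every isomorphism between the flows of two such factors is induced by an isomorphism of the factors. Every finite group of automorphisms of the flow lifts to an action on $M$.
\item {\rm\cite[Main Theorem]{MT09}} $\rho$ is approximately inner of rank $d_\rho$ if and only if $\wt\rho$ fixes $Z(\wt M)$ pointwise. It is centrally trivial if and only if it is modular.
\item {\rm\cite[Prop.~2.6]{Tom18}} If $\rho$ is irreducible and $\bar\rho\sigma$ is approximately inner of rank $d_\rho^2$, then $\rho$ and $\sigma$ are approximately unitarily equivalent.
\item {\rm\cite[Thm.~D]{Tom18}; see \cite[\S3.2]{HP23}} Let $\alpha,\beta$ be fully faithful cocycle actions of $\cC$ on $M$. Suppose that neither $\alpha_c$ nor $\beta_c$ is centrally trivial for any simple $c\not\cong1$, and that $\alpha_c$ and $\beta_c$ are approximately unitarily equivalent for all $c$. Then $\alpha$ and $\beta$ are cocycle conjugate.
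\end{enumerate}
\end{thm}

\begin{thm}\label{thm:unique}
Two representations $\alpha,\beta$ of $\cC$ on hyperfinite factors not of type {\rm I} are isomorphic if and only if $\cF_\alpha\cong\cF_\beta$.
\end{thm}

\begin{proof}
The flow is an isomorphism invariant by \eqref{eq:canon}. Suppose conversely that $\cF_\alpha\cong\cF_\beta$, and let $\psi:\cC^\alpha\to\cC^\beta$ be the isomorphism of Corollary~\ref{cor:core}.

\emph{Case 1: $\alpha$ is free.} Then $\beta$ is free too. On $\End(1)$, the functor $\psi$ is an isomorphism between the flows of weights of the two factors. It intertwines the modules, as these are characterized by $1_c\otimes f=\mo(c)(f)\otimes1_c$. By Theorem~\ref{thm:known}(1), we may therefore assume that $\alpha$ and $\beta$ act on the same factor, with the same modules.

For simple $c$, the endomorphism $\alpha_{\bar c}\beta_c$ has dimension $d_c^2$, and its canonical extension fixes $Z(\wt M)$ pointwise. By (2) and (3), $\alpha_c$ and $\beta_c$ are approximately unitarily equivalent. Taking direct sums, the same holds for all $c$. For simple $c\not\cong1$, neither $\alpha_c$ nor $\beta_c$ is modular, so neither is centrally trivial. Now (4) gives $\alpha\cong\beta$.

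\emph{Case 2: $\alpha$ is fully faithful.} Taking $\theta$-fixed points in $\psi$ shows that $\beta$ is fully faithful. By Proposition~\ref{prop:normal}, $\alpha$ extends to a Morita context $\cE$ in such a way that the other corner $\alpha_1$ is free. Extend $\beta$ to $\cE$ by Lemma~\ref{lem:extend}, and call the other corner $\beta_1$. Both $\alpha_1$ and $\beta_1$ act on hyperfinite factors not of type I, and $\cF_{\alpha_1}\cong\cF_{\beta_1}$ by Proposition~\ref{prop:invariant}. So $\alpha_1\cong\beta_1$ by Case~1, and $\alpha\cong\beta$ by Corollary~\ref{cor:restrict}(2).

\emph{Case 3: the general case.} Let $\cD$ be the completion of $(\cC^\alpha)^\theta$ under subobjects. It is a unitary fusion category, since its simple objects are summands of the finitely many $\alpha_c$ with $c\in\Irr(\cC)$. The representation $\alpha$ is the composite of a tensor functor $F:\cC\to\cD$ and a fully faithful representation $\alpha_1$ of $\cD$. Identifying $(\cC^\beta)^\theta$ with $(\cC^\alpha)^\theta$ by $\psi$, we similarly get $\beta\cong\beta_1\circ F$, with the same $F$.

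The morphism spaces of $\cD^{\alpha_1}$ are those of $\cC^\alpha$, cut down by $\theta$-invariant projections. So $\psi$ extends to an isomorphism $\cD^{\alpha_1}\to\cD^{\beta_1}$. By Corollary~\ref{cor:core} and Case~2, $\alpha_1\cong\beta_1$. Hence $\alpha\cong\beta$.
\end{proof}

\subsection{Existence of representations}

Two Tannakian flows $(G,j,X)$ and $(G',j',X')$ in $\cZ(\cC)$ are \emph{isomorphic} if there is an isomorphism $G\cong G'$ under which $j\cong j'$ as tensor functors, and $L^\infty(X)\cong L^\infty(X')$ as $(G\times\bbR)$-algebras. A Tannakian flow defines a functor $\cF_{G,j,X}$ on $\cZ(\cC)$ by
\[
\cF_{G,j,X}(jV)=\big(L^\infty(X)\otimes V\big)^G,
\]
and $\cF_{G,j,X}(z)=0$ for simple $z$ outside the image of $j$. Its product, unit, involution and $\bbR$-action come from those of $L^\infty(X)$.

\begin{lem}\label{lem:triple}
Two Tannakian flows are isomorphic if and only if the associated functors are.
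\end{lem}

\begin{proof}
One direction is clear. For the other, note that the fixed point set of each $g\in G$ is invariant under the flow. So $G$ acts freely, and every irreducible representation of $G$ occurs in $L^\infty(X)$. The image of $j$ is therefore the support of $\cF_{G,j,X}$. If two such functors are isomorphic, then $j'^{-1}j$ is a symmetric equivalence $\Rep(G)\to\Rep(G')$, and so comes from an isomorphism of groups. Evaluating at the algebra of functions on $G$ then recovers $L^\infty(X)$, with its action of $G\times\bbR$.
\end{proof}

A faithful $G$-grading of $\cC$ defines a fully faithful braided functor $j_G:\Rep(G)\to\cZ(\cC)$. It sends $V$ to $V\otimes1$, whose half-braiding with $c\in\cC_g$ is the action of $g^{-1}$ on $V$.

\begin{lem}\label{lem:flowfree}
Let $\alpha$ be free, let $G$ be as in Lemma~\ref{lem:free}, and write $Z(\wt M)=L^\infty(X)$. Then $\cF_\alpha\cong\cF_{G,j_G,X}$.
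\end{lem}

\begin{proof}
We have $\cF_\alpha(z)\subset L^\infty(X)\otimes\cC(1,z)$. For $z=j_GV$ and $c\in\cC_g$, the condition defining $\cF_\alpha(z)$ reads $(1\otimes g^{-1})s=(g\otimes1)s$. So $\cF_\alpha(j_GV)=(L^\infty(X)\otimes V)^G$, with the stated structure. By Lemma~\ref{lem:ladder},
\[
L^\infty(X)=\bigoplus_z\cF_\alpha(z)\otimes\cC(z,1).
\]
The terms with $z$ in the image of $j_G$ are the isotypic components of $L^\infty(X)$, and so exhaust it. For any other simple $z$, either $\cF_\alpha(z)=0$ or $\cC(z,1)=0$. The second alternative implies the first.
\end{proof}

The following is a unitary form of the correspondence between Tannakian subcategories and gradings of \cite[Prop.~2.9]{ENO11}.

\begin{lem}\label{lem:graded}
Let $j:\Rep(G)\to\cZ(\cC)$ be a fully faithful braided functor. There is a Morita context $\cE$ from $\cC$ to a faithfully $G$-graded category $\cD$ such that $\Theta_\cE\circ j\cong j_G$.
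\end{lem}

\begin{proof}
Let $A\in\Rep(G)$ be the algebra of functions on $G$, and let $Q$ be $j(A)$, viewed as a Q-system in $\cC$. Choose an indecomposable summand $\cN$ of the module category of right $Q$-modules. Let $\cE$ be the Morita context from $\cC$ to its dual $\cD$ with respect to $\cN$.

The object of $\cD$ underlying $\Theta_\cE(z)$ is the module endofunctor of $\cN$ given by the $Q$-bimodule $Q\otimes z$. Since $A\otimes V\cong A^{\oplus\dim V}$ as bimodules, each $\Theta_\cE(jV)$ is a multiple of $1_\cD$. So $V\mapsto\cD(1,\Theta_\cE jV)$ is a fiber functor. It is symmetric by naturality of the half-braidings, and may thus be identified with the forgetful functor.

The half-braiding with a simple $c\in\cD$ is a tensor automorphism of this fiber functor, that is, an element $g(c)^{-1}\in G$. By the hexagon axiom, $c\mapsto g(c)$ is a grading. It is faithful because $j$ is full.
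\end{proof}

\begin{thm}\label{thm:range}
The flow of weights of a fully faithful representation of $\cC$ is $\cF_{G,j,X}$ for a Tannakian flow which is unique up to isomorphism. This gives a bijection from the isomorphism classes of fully faithful representations on hyperfinite factors not of type {\rm I} to the isomorphism classes of Tannakian flows in $\cZ(\cC)$.

The factor is of type {\rm II}, ${\rm III}_1$, ${\rm III}_\lambda$ with $0<\lambda<1$, or ${\rm III}_0$, according as $X$ is a line, a point, a circle, or not transitive.
\end{thm}

\begin{proof}
The first assertion follows from Propositions~\ref{prop:normal} and~\ref{prop:invariant}, together with Lemmas~\ref{lem:flowfree} and~\ref{lem:triple}. By Proposition~\ref{prop:normal}, $X$ is a finite ergodic extension of the flow of weights of the factor, which gives the last assertion. Injectivity is Theorem~\ref{thm:unique}.

For surjectivity, let $(G,j,X)$ be given. By Lemmas~\ref{lem:graded} and~\ref{lem:extend} and Proposition~\ref{prop:invariant}, we may assume that $\cC$ is $G$-graded and $j=j_G$. By Theorem~\ref{thm:known}(1), there are an infinite hyperfinite factor $N$ with flow $X$ and an action $\gamma$ of $G$ on $N$ which induces the given action on $X$.

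Let $\beta$ be a fully faithful representation of $\cC$ on the hyperfinite $\rm II_\infty$ factor $B$. It exists by a theorem of Popa; see \cite[Cor.~3.16]{HP23}. It is free, as $B$ is semifinite. Its modules form a finite group of translations of the line, and so are trivial. This means that $d_c\Tr\circ\,\phi_{\beta_c}=\Tr$ for simple $c$.

Define a representation on $N\otimes B$ by
\[
\alpha_c=\gamma_g\otimes\beta_c\qquad(c\in\cC_g),
\]
with the tensor structure of $\beta$. Computing with weights $\varphi\otimes\Tr$, we find that the core is $\wt N\otimes B$ and that $\wt\alpha_c=\wt\gamma_g\otimes\beta_c$. Hence $(\id,\wt\alpha_c)\subset\wt N\otimes(\id,\beta_c)$. So $\alpha$ is free, and $\mo(c)=g$ for simple $c\in\cC_g$. By Lemma~\ref{lem:flowfree}, its flow is $\cF_{G,j_G,X}$.
\end{proof}

\section{Classification of commutants}

\subsection{The main theorem}

\begin{thm}[Thm.~\ref{A}]\label{thm:main}
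Let $\alpha_i:\cC_i\to\Bim(R_i)$ be representations of unitary fusion categories on hyperfinite factors not of type {\rm I}. The following are equivalent:
\begin{enumerate}
\item $\cC_0'$ and $\cC_1'$ are equivalent as dagger tensor categories.
\item $\alpha_0$ and $\alpha_1$ are Morita equivalent.
\item There is a braided equivalence $\Theta:\cZ(\cC_0)\to\cZ(\cC_1)$ with $\cF_{\alpha_1}\circ\Theta\cong\cF_{\alpha_0}$.
\end{enumerate}
If the $\alpha_i$ are fully faithful, then {\rm(3)} says that $\Theta$ carries one Tannakian flow to the other, and the conditions are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{3}
\item $\cC_0'$ and $\cC_1'$ are equivalent as bicommutant categories, in the sense of {\rm\cite{HP23}}.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thm:rigid} gives (1)$\Leftrightarrow$(2), and Proposition~\ref{prop:invariant} gives (2)$\Rightarrow$(3).

Assume (3), and choose a Morita context $\cE$ with $\Theta_\cE\cong\Theta$. Extend $\alpha_0$ to $\cE$ by Lemma~\ref{lem:extend}, and let $\beta:\cC_1\to\Bim(S)$ be the other corner. We first check that $S$ is a factor. For $z\in\cZ(\cC_0)$, Corollary~\ref{cor:restrict} and \eqref{eq:canon} give
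\[
\cF_{\Bim(S)}(\Theta z)\cong\cF_{\Bim(R_0)}(z)=\cF_{\alpha_0}(z)^\theta\cong\cF_{\alpha_1}(\Theta z)^\theta=\cF_{\Bim(R_1)}(\Theta z).
\]
By Lemma~\ref{lem:ladder} with $a=b=1$, we conclude that $\dim Z(S)=\dim Z(R_1)=1$.

So $S$ is a hyperfinite factor not of type I. By Proposition~\ref{prop:invariant}, $\cF_\beta\cong\cF_{\alpha_1}$. By Theorem~\ref{thm:unique}, $\beta\cong\alpha_1$, which proves (2).

Finally, suppose that the $\alpha_i$ are fully faithful. The reformulation of (3) is Lemma~\ref{lem:triple}, and (4) implies (1) by definition. In (2), the representation of the Morita context is fully faithful by Frobenius reciprocity. So (4) follows from \cite[Thm.~A and Cor.~6.7]{HP23}.
\end{proof}

\subsection{Examples and applications}

Call an invertible object of $\cZ(\cC)$ a \emph{boson} if its self-braiding is the identity. For a boson $z$, let $k(z)$ be the order of the underlying invertible object of $\cC$. Let $R_\lambda$ be the hyperfinite $\rm III_\lambda$ factor, $0<\lambda<1$.

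\begin{cor}\label{cor:powers}
The fully faithful representations of $\cC$ on $R_\lambda$, up to isomorphism, correspond bijectively to the bosons of $\cZ(\cC)$, up to isomorphism. The commutants associated with $(\cC_0,\lambda_0,z_0)$ and $(\cC_1,\lambda_1,z_1)$ are equivalent if and only if $\lambda_0^{k(z_0)}=\lambda_1^{k(z_1)}$ and some braided equivalence $\cZ(\cC_0)\to\cZ(\cC_1)$ sends $z_0$ to $z_1$.
\end{cor}

\begin{proof}
Here $X$ is a circle, of some length $\ell$, and $G$ is the group of rotations of some order $n$. This group has a distinguished generating character, and $j$ is determined by its image $z$, which may be any boson of order $n$.

By Lemma~\ref{lem:ladder}, $Z(\wt M)$ is the sum of the spaces $\cF_\alpha(z^i)$, over those $i\in\bbZ/n$ which are multiples of $k(z)$. These are isotypic components of $L^\infty(X)$, and their sum is the algebra of functions on a circle of length $\ell/k(z)$. So the factor is of type $\rm III_\lambda$ exactly when $\ell=-k(z)\log\lambda$. Now apply Theorems~\ref{thm:range} and~\ref{thm:main}.
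\end{proof}

\begin{ex}\label{ex:Z2}
Let $\cC$ be the category of $\bbZ/2$-graded finite dimensional Hilbert spaces. Its center has three bosons $1$, $e$, $m$, with $k(1)=k(e)=1$ and $k(m)=2$. The three representations on $R_\lambda$ have pairwise inequivalent commutants. A braided autoequivalence exchanges $e$ and $m$. So the commutant for $m$ on $R_\lambda$ is equivalent to the commutant for $e$ on $R_{\lambda^2}$, and $\cC'$ does not determine $\lambda$.
\end{ex}

\begin{cor}\label{cor:when}
If $\cZ(\cC)$ has no non-trivial Tannakian subcategory, then $\cC$ has exactly one fully faithful representation, up to isomorphism, on each hyperfinite factor not of type {\rm I}. The commutant then depends only on the factor and on the Morita class of $\cC$. Otherwise, $\cC$ has two fully faithful representations with inequivalent commutants on one hyperfinite factor.
\end{cor}

\begin{proof}
When $G$ is trivial, $X$ is the flow of weights of the factor, by Lemma~\ref{lem:ladder}. This gives the first part. Given $j$ with $G\ne1$, let $G$ permute the factors of $X=W^G$, for a non-trivial weakly mixing flow $W$. We get a representation on some factor $R$. The trivial group and the flow of weights of $R$ give another representation on $R$. The two commutants are inequivalent by Theorem~\ref{thm:main}.
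\end{proof}

A finite index, finite depth inclusion $\iota:N\to M$ of type III factors generates a Morita context $\cE$ with fusion corners. The pair $(\cE,\iota)$ is its standard invariant. The tautological representation of $\cE$ has a Tannakian flow in $\cZ(\cE)$.

\begin{cor}\label{cor:subfactor}
Two finite index, finite depth inclusions of hyperfinite type {\rm III} factors are isomorphic if and only if some equivalence of their standard invariants carries one Tannakian flow to the other. For a given standard invariant, every Tannakian flow in which $X$ is not the line occurs.
\end{cor}

\begin{proof}
The condition is clearly necessary. If it holds, the two representations of $\cE$ are isomorphic, by Theorem~\ref{thm:unique} and Corollary~\ref{cor:restrict}(2). We obtain isomorphisms $\Phi_N:N\to N_1$ and $\Phi_M:M\to M_1$ such that $\Phi_M\iota$ is unitarily equivalent to $\iota_1\Phi_N$. Perturbing $\Phi_M$ by an inner automorphism gives an isomorphism of inclusions. Existence follows from Theorem~\ref{thm:range} and Lemma~\ref{lem:extend}.
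\end{proof}

\begin{rem}
Theorem~\ref{thm:rigid} holds for infinite categories, but our proof of Theorem~\ref{thm:unique} does not. The group $K$ in Proposition~\ref{prop:normal} may then be an infinite compact group, so that $M\subset P$ has infinite index. We do not know whether the category $\cC^\alpha$, with its flow, classifies the representations of an arbitrary amenable unitary tensor category on hyperfinite factors not of type I.
\end{rem}

\end{document}
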